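\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Continuity of the full Lyapunov spectrum of bunched cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study H\"older \(\GL_d(\R)\)-cocycles over subshifts of finite type. We show that, in every dimension, all the Lyapunov exponents are continuous under fiber bunching if the shift is one-sided, and under cubic fiber bunching if it is two-sided. No smaller power in these bunching conditions works for all dimensions.
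\end{abstract}
\maketitle

\section{Introduction}

\subsection{Continuity of the spectrum}

Let \((\Sigma,\s)\) be a transitive two-sided subshift of finite type with the distance \(d(x,y)=\theta^{\min\{|n|:\,x_n\ne y_n\}}\), and let \(\mu\) be the Gibbs state of a H\"older potential. A Lipschitz map \(A:\Sigma\to\GL_d(\R)\) defines products \(A^n(x)=A(\s^{n-1}x)\cdots A(x)\), whose singular values grow at rates
\[\lambda_1(A,\mu)\ge\cdots\ge\lambda_d(A,\mu).\]
H\"older maps are included, by changing \(\theta\in(0,1)\). We ask when these \(d\) numbers are continuous functions of \(A\). Say that \(A\) is \emph{\(r\)-bunched} if there are constants \(C\) and \(K>1\) such that
\begin{equation}\label{bunching}
\|A^n(x)\|\,\|A^n(x)^{-1}\|\le CK^n\ \text{ for all } x,n,\qquad\text{and}\qquad K^r\theta<1 .
\end{equation}
The case \(r=1\) is the usual fiber bunching. We have

\begin{theorem}\label{main}
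For every \(d\), the exponents \(\lambda_1,\ldots,\lambda_d\) are continuous, for the Lipschitz norm, at every \(3\)-bunched cocycle. For every \(r<3\) this fails at some \(r\)-bunched cocycle over a Bernoulli shift.
\end{theorem}

Over one-sided shifts the same statement holds with \(1\) in place of \(3\) (theorems \ref{onesided} and \ref{sharp}). In both cases the measure is allowed to vary as well.

Some hypothesis is needed, by the examples of Bochi \cite{bochi}, Bocker and Viana \cite{bv} and Butler \cite{butler}. Bocker and Viana proved continuity for independent products of \(2\times2\) matrices. They asked about Markov products, about higher dimensions and about fiber-bunched cocycles \cite[Problem 7.6]{bv}. For \(d=2\), Markov products were treated by Malheiro and Viana \cite{mv}, and fiber-bunched cocycles by Backes, Brown and Butler \cite{bbb}, who thereby proved \cite[Conjecture 10.12]{viana}. For general \(d\), independent products were treated by Avila, Eskin and Viana \cite{aev}. Recent work on moduli of continuity concerns independent products \cite{bstv,barrientos,lv} or Markov products with \(d=2\) \cite{tall}. For H\"older cocycles with \(d\ge3\), the published results that we know of make additional assumptions, such as pinching and twisting \cite{dkp}. Theorem \ref{main} assumes nothing of this kind.

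\subsection{Stable spaces and one step extensions}

The main difficulty is in the intermediate exponents. For independent products they are recovered from the top exponents of the exterior powers. This reduction is lost for bunched cocycles, because passing to \(\wedge^jA\) may replace \(K\) by \(K^{\min(j,d-j)}\). It can only lead to conditions which deteriorate with the dimension.

Our argument resembles the scheme that Ledrappier and Lessa \cite{ll} devised to prove exact dimensionality of stationary measures. They study an unstable flag through its position relative to the stable flag, which is independent of it. They then cut the problem into a finite chain of one step extensions between spaces of configurations of subspaces. Like them, we work relative to the stable space. Our configurations consist of the stable space \(S\), seen as a decomposable linear form on \(\wedge^j\R^d\), and a subspace \(F\subset\wedge^j\R^d\) on which \(S\) almost vanishes. One step adds a line to \(F\). The quantity carried along the chain is an expected exit time instead of an entropy (lemma \ref{mainlemma}).

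For H\"older cocycles \(F\) depends on the future, so it is not independent of \(S\). The new point is a way to restore enough independence after each step (proposition \ref{freezing}). We look only at the variety that \(F\) cuts out in the Grassmannian, where the cocycle distorts distances by at most \(CK^n\) whatever \(j\) is. This variety is not a continuous function of \(F\). However, a semi-algebraic stratification makes it almost Lipschitz at a well chosen scale.

The role of an invariant bundle of slow vectors goes back to Furstenberg and Kifer \cite{fk}. Its name, the equator, and the idea of an induction on the dimension of subspaces which stay near it, come from \cite{aev}.

\subsection{The exponent three}

The standard reduction of a two-sided cocycle to a one-sided one replaces \(\theta\) by \((K\theta)^{1/2}\), and \(K(K\theta)^{1/2}<1\) means \(K^3\theta<1\). A loss of regularity of this type also leads to the strong bunching hypothesis of Bochi and Garibaldi \cite{bg}. The second half of theorem \ref{main} shows that here the loss is real. As in \cite{bochi,bv,butler}, we perturb the cocycle so that, after a rare word, an unstable vector becomes stable. For an intermediate exponent this requires solving a non-linear equation in the Oseledets spaces. Successive linearizations of this equation can be realized by a Lipschitz perturbation as soon as \(K^3\theta>1\).

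The dimension of our examples grows as \(r\) tends to \(3\). We do not determine the best condition in a given dimension, and we give no modulus of continuity.

\subsection{Organization of the paper}

Section \ref{results} contains the precise statements. Section \ref{reduction} reduces the two-sided case to the one-sided case. We introduce the families of subspaces that we iterate in section \ref{sections}, and prove the semi-algebraic estimate in section \ref{grassmannian}. The equator is constructed in section \ref{equatorsection}. Theorem \ref{onesided} is proved in section \ref{exit} and theorem \ref{sharp} in section \ref{example}.

\section{Statement of results}\label{results}

We fix a transitive subshift of finite type \(\Sigma\), one-sided or two-sided, with the distance above. A cocycle is a Lipschitz map \(\Sigma\to\GL_d(\R)\). All words are admissible, and \([w]\) is the cylinder of sequences which read \(w\) starting from coordinate \(0\).

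\subsection{Measures and convergence}

For \(\Delta\ge1\), let \(\mathcal M_\Delta\) be the set of ergodic invariant probabilities \(\nu\) such that
\begin{equation}\label{product}
\nu[a]\ge\Delta^{-1},\qquad \Delta^{-1}\nu[w]\nu[w']\le\nu[ww']\le\Delta\,\nu[w]\nu[w']
\end{equation}
for all symbols \(a\) and words \(ww'\). Gibbs states of H\"older potentials, and in particular fully supported Markov measures, satisfy (\ref{product}) with \(\Delta\) locally bounded in terms of the potential (see \cite{bowen}).

We write \((B_i,\nu_i)\to(A,\mu)\) if \(B_i\to A\) uniformly with bounded Lipschitz constants, \(\nu_i\to\mu\) weakly, and all these measures belong to a single \(\mathcal M_\Delta\).

\subsection{Continuity results}

\begin{theorem}[One-sided shifts]\label{onesided}
Let \(\Sigma\) be one-sided and \(A\) be \(1\)-bunched. If \((B_i,\nu_i)\to(A,\mu)\), then \(\lambda_j(B_i,\nu_i)\to\lambda_j(A,\mu)\) for \(j=1,\ldots,d\).
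\end{theorem}

\begin{theorem}[Two-sided shifts]\label{twosided}
The same conclusion holds if \(\Sigma\) is two-sided and \(A\) is \(3\)-bunched.
\end{theorem}

A cocycle which depends only on \(x_0\) is \(1\)-bunched once \(\theta\) is small. Hence

\begin{corollary}[Markov products]
Consider products of matrices of \(\GL_d(\R)\) driven by an irreducible finite Markov chain. All the exponents are jointly continuous in the matrices and the transition probabilities, as long as the set of transitions of positive probability is fixed.
\end{corollary}

\subsection{Optimality}

\begin{theorem}[Optimality of the bunching conditions]\label{sharp}
Let \(\Sigma\) be the two-sided full shift on two symbols, \(\theta\in(0,1)\) and \(0<r<3\). There are a Bernoulli measure \(\mu\), a dimension \(d\), an \(r\)-bunched cocycle \(A\) depending only on \(x_0\), and cocycles \(B_n\) converging to \(A\) in the Lipschitz norm, whose Lyapunov spectra with respect to \(\mu\) do not converge to that of \(A\).

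The same holds over the one-sided full shift for \(0<r<1\).
\end{theorem}

We set \(\Lambda_j=\lambda_1+\cdots+\lambda_j\), so that
\begin{equation}\label{inf}
\Lambda_j(B,\nu)=\inf_n\frac1n\int\log\|\wedge^jB^n\|\,d\nu .
\end{equation}

\section{Proof of theorem \ref{twosided}}\label{reduction}

\subsection{Distortion}

Let \((B_i,\nu_i)\to(A,\mu)\), where \(A\) is \(r\)-bunched for some \(r\ge1\). Let \(\B\) consist of \(A\) and the \(B_i\). By a \emph{product of length \(n\)} we mean a map \(\Pi(x)=B^{(n-1)}(\s^{n-1}x)\cdots B^{(0)}(x)\) with all \(B^{(l)}\in\B\). Increase \(K\) slightly and discard finitely many \(B_i\). Cutting a product into long blocks, we get
\begin{equation}\label{uniformbunching}
\|\Pi(x)\|\,\|\Pi(x)^{-1}\|\le CK^n
\end{equation}
for all products of length \(n\), still with \(K^r\theta<1\). Constants denoted by \(C\) may change from line to line, and never depend on \(i\).

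\begin{lemma}\label{distortion}
Let \(\Pi\) be a product of length \(n\) and \(\eta\le 1\). If \(d(\s^lx,\s^ly)\le\theta^{n-l}\eta\) for \(0\le l<n\), then \(\|\Pi(x)\Pi(y)^{-1}-\id\|\le C\eta\).
\end{lemma}
\begin{proof}
Write \(B^{(l)}(\s^lx)=(\id+e_l)B^{(l)}(\s^ly)\), where \(\|e_l\|\le C\theta^{n-l}\eta\). Then \(\Pi(x)\Pi(y)^{-1}\) is the product over \(l\) of the conjugates of \(\id+e_l\) by the last \(n-l-1\) factors of \(\Pi(y)\). By (\ref{uniformbunching}) these conjugates are \(\id+O((K\theta)^{n-l}\eta)\).
\end{proof}

\subsection{Reduction to one-sided shifts}

The following construction, by stable holonomies, is classical (see \cite{bgv}). We need the precise regularity of its output.

\begin{lemma}\label{holonomy}
Let \(\Sigma\) be two-sided. Each \(B\in\B\) is continuously cohomologous to a map \(\widetilde B\) which depends only on the non-negative coordinates. The maps \(\widetilde B\) are uniformly Lipschitz for the parameter \((K\theta)^{1/2}\), and \(\widetilde B_i\to\widetilde A\) uniformly.
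\end{lemma}
\begin{proof}
If \(y,z\) have the same non-negative coordinates, set \(H_t(y,z)=B^t(z)^{-1}B^t(y)\). Then \(H_{t+1}=H_t\,(\id+O((K\theta)^t))\). So \(H_t\) is uniformly bounded and has a limit \(H\), with \(\|H-H_t\|\le C(K\theta)^t\). Let \(\pi x\) be obtained from \(x\) by replacing its past with one that depends only on \(x_0\). Set
\[\widetilde B(x)=H(\s x,\pi\s x)B(x)H(x,\pi x)^{-1}=H(\s\pi x,\pi\s x)B(\pi x).\]
This depends only on the non-negative coordinates, and \(\widetilde B_i\to\widetilde A\) uniformly.

Suppose that \(x,x'\) agree in the coordinates \(0,\ldots,n\), with \(n\ge1\). Then \(y=\s\pi x\) and \(y'=\s\pi x'\) agree in all coordinates less than \(n\), and so do \(z=\pi\s x\) and \(z'=\pi\s x'\). Let \(t=\lfloor n/2\rfloor\). By lemma \ref{distortion}, \(B^t(y')=(\id+O(\theta^{n-t}))B^t(y)\), and likewise for \(z\). Therefore
\[H_t(y',z')-H_t(y,z)=H_t(y,z)B^t(y)^{-1}O(\theta^{n-t})B^t(y)=O((K\theta)^{n/2}).\]
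The same bound holds for \(H-H_t\), which proves the lemma.
\end{proof}

Continuously cohomologous cocycles have the same exponents and satisfy (\ref{bunching}) with the same \(K\). If \(K^3\theta<1\), then \(\widetilde A\) is \(1\)-bunched for the parameter \((K\theta)^{1/2}\). So theorem \ref{twosided} follows from theorem \ref{onesided}.

\section{Sections}\label{sections}

Until the end of section \ref{exit} we are in the setting of theorem \ref{onesided}, with \(\B\) as above and \(K\theta<1\).

By (\ref{inf}), \(\limsup\Lambda_j(B_i,\nu_i)\le\Lambda_j(A,\mu)\), and \(\Lambda_d\) is continuous. The sequence \(j\mapsto\Lambda_j\) is concave, and it is affine wherever the exponents coincide. It is therefore enough to fix \(j<d\) with
\[g:=\lambda_j(A,\mu)-\lambda_{j+1}(A,\mu)>0\]
and to prove that
\begin{equation}\label{goal}
\liminf_{i\to\infty}\Lambda_j(B_i,\nu_i)\ge\Lambda:=\Lambda_j(A,\mu).
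\end{equation}

\subsection{Conditional measures}

Let \(\nu\in\mathcal M_\Delta\) and let \(w=w_0\ldots w_t\) be a word ending in \(a\). Denote by \(\nu_w\) the law of \(\s^tx\) given \(x\in[w]\). By (\ref{product}), with \(D=\Delta^5\),
\begin{equation}\label{conditional}
D^{-1}\nu|_{[a]}\le\nu_w\le D\nu|_{[a]},\qquad \nu_w[ab]\ge D^{-1}\ \text{ for every word } ab .
\end{equation}
We will often apply (\ref{conditional}) at stopping times of the sequence \(x_0,x_1,\ldots\).

\subsection{Singular directions}

Let \(V=\wedge^j\R^d\), with the natural action of \(\GL_d(\R)\). Let \(X\subset\PP(V^*)\) be the Grassmannian of decomposable forms. Points of projective spaces are represented by unit vectors. The distance between two subspaces of equal dimension is the norm of the difference of their orthogonal projections. A matrix \(h\) acts on \(X\) by \(h\cdot\ell=\ell\circ\wedge^jh^{-1}\). This is its action on the \(j\)-planes of \((\R^d)^*\), so
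\begin{equation}\label{grasslip}
d(h\cdot\ell,h\cdot\ell')\le C\|h\|\,\|h^{-1}\|\,d(\ell,\ell')\qquad(\ell,\ell'\in X).
\end{equation}

For subspaces \(F,E\subset V\), let \(|\ell|_F\) be the norm of the restriction of \(\ell\) to \(F\). It is \(2\)-Lipschitz in \(\ell\). Set
\[X(F)=\{\ell\in X:|\ell|_F=0\},\qquad e(F,E)=\max_{v\in F,\,|v|\le1}\dist(v,E).\]

For \(B\in\B\) write \(M_n(x)=\wedge^jB^n(x)\), and fix \(C_0\) with \(\|M_1^{\pm1}\|\le e^{C_0}\). Let \(q_n(x)\le1\) be the ratio of the two largest singular values of \(M_n(x)\). Choose, measurably, top singular directions \(u_n(x)\in V\) and \(s_n(x)\in X\), so that \(M_n/\|M_n\|\) is within \(q_n\) of \(u_n\otimes s_n\). These directions are continuous in \((B,x)\) where \(q_n<1\). For non-zero \(\xi\in V^*\) and \(v\in V\),
\begin{equation}\label{align}
d(\xi\circ M_n,s_n)\le q_n\frac{|\xi|\,\|M_n\|}{|\xi\circ M_n|},\qquad d(M_nv,u_n)\le q_n\frac{\|M_n\|\,|v|}{|M_nv|}.
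\end{equation}
Moreover, for \(0<\delta\le1\),
\begin{equation}\label{slow}
e(M_nF,E)\le\delta\ \text{ and }\ \dist(u_n,E)\ge2\delta\quad\Longrightarrow\quad|s_n|_F\le2q_n/\delta .
\end{equation}
Indeed, a unit vector \(v\in F\) satisfies \(2\delta|s_n(v)|-q_n\le\delta(|s_n(v)|+q_n)\).

For \((A,\mu)\), the Oseledets theorem gives the following almost everywhere. The ratio \(q_n\) tends to \(0\), and \(s_n(x)\) tends to a form \(S(x)\in X\) with \(S(\s x)=A(x)\cdot S(x)\). On the natural extension, the top Oseledets line \(E^u(x)\subset V\) is not killed by \(S(x)\), and \(d(u_n(x),E^u(\s^nx))\to0\).

\subsection{Twists and sections}

A \emph{twist} over a symbol \(a\) is a uniform limit of maps
\[[a]\times[a]\ni(y,y')\mapsto\Pi(wy)\Pi(wy')^{-1},\]
where \(w\) is a word of length \(n\ge0\) which can precede \(a\), and \(\Pi\) is a product of length \(n\). A twist \(h\) satisfies \(h(y,y')h(y',y'')=h(y,y'')\), and \(\|h(y,y')-\id\|\le Cd(y,y')\) by lemma \ref{distortion}. So the twists form a compact set.

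A \emph{section} of dimension \(k\) over \(a\) is a map \(F:[a]\to\Gr_k(V)\) such that \(F(y)=h(y,y')F(y')\) for some twist \(h\) and all \(y,y'\). Sections are uniformly Lipschitz and form a compact set. Constant maps are sections, and every section is a sum of sections of dimension one.

Given \(B\in\B\), the \emph{image} of \(F\) along a word \(w_0\ldots w_t\) with \(w_0=a\) is the map
\[[w_t]\ni y\mapsto B^t(w_0\ldots w_{t-1}y)F(w_0\ldots w_{t-1}y).\]
It is again a section, and we say that it has \emph{age} \(t\). For \(x\in[a]\) we denote by \(F_t\) the image along \(x_0\ldots x_t\). Thus the section \(F_t\) is known at time \(t\), and \(F_t(\s^tx)=B^t(x)F(x)\).

\section{Linear sections of the Grassmannian}\label{grassmannian}

The next proposition replaces a subspace which depends on the whole future with one that is known at a finite time \(n\). The replacement remains accurate until time \((1+c)n\).

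\begin{proposition}[Freezing a subspace]\label{freezing}
There are \(c\in(0,1)\) and an integer \(m\) such that for each \(\e>0\) there is \(R_0\ge1\) with the following property. Let \(R\ge R_0\) and let \(\Omega\subset\Sigma\) be a Borel set. Let \(G:\Omega\to\Gr_k(V)\) have Lipschitz constant at most \(e^{R/R_0}\), and let \(\ell:\Omega\to X\) satisfy \(|\ell(x)|_{G(x)}\le e^{-R}\).

Then \(\Omega\) is a union of \(m\) Borel pieces. To each piece \(\Omega'\) are associated an integer \(n\in[R/R_0,\e R]\) and, for each word \(z\) of length \(n+1\), a subspace \(P^z\in\Gr_k(V)\), such that
\[|B^t(x)\cdot\ell(x)|_{B^t(x)P^z}\le e^{-cn}\]
for all \(x\in\Omega'\cap[z]\), \(B\in\B\) and \(0\le t\le(1+c)n\).
\end{proposition}

\subsection{Stratification}

We use the following facts of semi-algebraic geometry (see \cite{bcr,dries}).
\begin{itemize}
\item Sets decompose into finitely many \(C^1\) cells, and functions are continuous outside a closed set of lower dimension.
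\item A family of non-empty sets has a semi-algebraic selection.
\item In a family of functions of one variable, the number of intervals of monotonicity is bounded.
\item A function on \((0,1]\) grows at most like a power of \(1/t\) as \(t\to0\).
\item If \(f_1,f_2\) are continuous on a compact set and \(f_1\) vanishes where \(f_2\) does, then \(|f_1|^p\le C|f_2|\) for some \(p\) and \(C\) (\L ojasiewicz's inequality).
\end{itemize}

Let \(\cP_0=\{P\in\Gr_k(V):X(P)\neq\emptyset\}\), and set \(f(P,\ell)=\dist(\ell,X(P))\) on \(\cP_0\times X\). This function is bounded, semi-algebraic, and \(1\)-Lipschitz in \(\ell\). Generic Lipschitz continuity of semi-algebraic set-valued maps is due to Daniilidis and Pang \cite{dp}. We prove the version that we need.

\begin{lemma}\label{tame}
Let \(\cP\subset\cP_0\) be non-empty, compact and semi-algebraic. There are a compact semi-algebraic set \(\cP'\subset\cP\) of smaller dimension and constants \(C,p\ge1\) such that, for \(P\in\cP\setminus\cP'\), \(P'\in\cP\) and \(\ell\in X\),
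\[|f(P,\ell)-f(P',\ell)|\le\frac{C\,d(P,P')}{\dist(P,\cP')^{p}},\qquad f(P,\ell)\le\frac{C\,|\ell|_P^{1/p}}{\dist(P,\cP')}.\]
Here the distance to the empty set is \(1\).
\end{lemma}
\begin{proof}
Outside a closed set of smaller dimension, \(\cP\) is a finite union of relatively open \(C^1\) cells. Take coordinates on one of them and a coordinate vector \(\mathbf e\). Consider the semi-algebraic function
\[b(P)=\sup_{\ell\in X}\ \limsup_{h\to0}\frac{|f(P+h\mathbf e,\ell)-f(P,\ell)|}{|h|}\in[0,\infty].\]
Suppose that \(b=\infty\) on an open set, and let \(t\mapsto P_t\) be a segment in this set with velocity \(\mathbf e\). Choose \(\ell_R(t)\), semi-algebraic in \((R,t)\), for which the upper limit at \(P_t\) is at least \(R\). Since \(f\) is \(1\)-Lipschitz in \(\ell\),
\[R\le\Big|\frac{d}{dt}f(P_t,\ell_R(t))\Big|+|\ell_R'(t)|\]
for all but finitely many \(t\). The integral of the right-hand side is bounded independently of \(R\), because the functions involved are bounded and have a bounded number of intervals of monotonicity. This is a contradiction.

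So there is a closed set \(\cP'\) of smaller dimension outside which all the functions \(b\) are finite and continuous. There \(f\) is locally Lipschitz in \(P\), uniformly in \(\ell\). By compactness, the supremum of \(|f(P,\ell)-f(P',\ell)|/d(P,P')\) over all \(\ell\), all \(P'\neq P\), and all \(P\) with \(\dist(P,\cP')\ge t\) is finite for each \(t>0\). It is a semi-algebraic function of \(t\), and the first inequality follows.

The function \(\dist(P,\cP')f(P,\ell)\) is continuous on \(\cP\times X\) and vanishes where \(|\ell|_P\) does. So the second inequality is \L ojasiewicz's.
\end{proof}

\subsection{Proof of proposition \ref{freezing}}

Repeated use of lemma \ref{tame} gives sets \(\cP_0\supset\cP_1\supset\cdots\supset\cP_m=\emptyset\). We take \(m\), \(C\) and \(p\) valid for all these sets and for all \(k\). Choose \(c\in(0,1)\) with \(K^{1+c}\theta e^{3c}\le1\). Choose \(\omega\ge\max(2,1/\e)\) so large that \((p+1)/\omega\le c\) and \(e^{-\omega/p}\le\theta\). The constant \(R_0\) will be much larger than \(\omega^{2m+1}\).

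For \(x\in\Omega\) let \(l<m\) be the smallest index with
\[\dist(G(x),\cP_{l+1})\ge\exp(-R/\omega^{2l+2}).\]
The pieces are the level sets of \(l\), and the associated integer is \(n=\lfloor R/\omega^{2l+1}\rfloor\). On such a piece \(\dist(G(x),\cP_l)\le Ce^{-\omega n}\). For \(l>0\) this is the minimality of \(l\). For \(l=0\) it holds because \(G(x)\) is within \(Ce^{-R}\) of a subspace killed by \(\ell(x)\).

Let \(\overline G(x)\) be a point of \(\cP_l\) nearest to \(G(x)\). Then \(\dist(\overline G(x),\cP_{l+1})\ge C^{-1}e^{-n/\omega}\) and \(|\ell(x)|_{\overline G(x)}\le Ce^{-\omega n}\). By the second inequality of lemma \ref{tame},
\[f(\overline G(x),\ell(x))\le C\theta^ne^{n/\omega}.\]
If \([z]\) meets the piece, pick \(x'\) in the intersection and set \(P^z=\overline G(x')\). For every \(x\) in the intersection,
\[d(\overline G(x),P^z)\le e^{R/R_0}\theta^n+Ce^{-\omega n}\le C\theta^ne^{n/\omega}.\]
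The first inequality of lemma \ref{tame} now shows that \(\ell(x)\) is within \(C\theta^ne^{cn}\) of a point of \(X(P^z)\).

By (\ref{grasslip}) and (\ref{uniformbunching}), for \(t\le(1+c)n\) the form \(B^t(x)\cdot\ell(x)\) is within \(CK^{(1+c)n}\theta^ne^{cn}\le Ce^{-2cn}\) of \(X(B^t(x)P^z)\). This proves the proposition when \(R_0\) is large. \qed

\section{The equator}\label{equatorsection}

\subsection{Construction}

\begin{proposition}[Existence of the equator]\label{equator}
There is an \(A\)-invariant family of subspaces \(E(x)\subsetneq V\), which is a section over each symbol, such that \(S(x)\) vanishes on \(E(x)\) for \(\mu\)-a.e. \(x\). Furthermore, for every section \(F\) and \(\mu\)-a.e. \(x\) in its domain, if \(S(x)\) vanishes on \(F(x)\) then \(F(x)\subset E(x)\).
\end{proposition}
\begin{proof}
In this proof images are taken under \(A\). If sections \(F^{(n)}\) converge to \(F\) and \(\eta_n\to0\), then
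\begin{equation}\label{closed}
\mu\{|S|_F=0\}\ge\limsup\mu\{|S|_{F^{(n)}}\le\eta_n\}.
\end{equation}

Let \(k\ge0\) be the largest dimension of a section \(F\) with \(\mu\{|S|_F=0\}>0\). By martingale convergence and (\ref{conditional}), \(F\) has images for which \(\{|S|_{F_t}\ne0\}\) has arbitrarily small measure. A limit of these is killed by \(S\) almost everywhere on its domain, and so are its images. This gives such a section of dimension \(k\) over each symbol. We choose one for each symbol and call the result \(E\).

It is enough to prove the last assertion for a section \(v\) of dimension one. If it fails, there are \(\rho>0\) and a set \(\Omega\) of positive measure on which \(S\) kills \(G=E+v\) and \(e(v,E)\ge\rho\). The map \(G\) is Lipschitz on \(\Omega\). Apply proposition \ref{freezing} with \(\ell=S\), \(\e=1\) and \(R\) large. Some piece has measure at least \(\mu(\Omega)/m\), so it occupies at least this proportion of some cylinder \([z]\). Let \(P\) be the image along \(z\) of the constant section \(P^z\). By (\ref{conditional}),
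\[\mu\{|S|_P\le e^{-cn}\}\ge\mu(\Omega)/(mD).\]
Letting \(R\to\infty\) and using (\ref{closed}), we contradict the maximality of \(k\).

Finally, an image of \(E\) is killed by \(S\) almost everywhere. It is therefore contained in \(E\) almost everywhere, and everywhere by continuity. So \(E\) is invariant.
\end{proof}

The \emph{height} of a section is \(\hgt F=\max_xe(F(x),E(x))\). We say that \(F\) is \emph{\(\rho\)-free} if \(e(F(x),E(x))\ge\rho\) for all \(x\) in its domain. From now on, images and the objects \(M_n,q_n,u_n,s_n\) refer to \(B_i\), unless we say otherwise.

\subsection{Sections away from the equator}

\begin{lemma}[Old sections]\label{old}
There is \(\Theta>1\) such that for every \(\rho>0\) there is \(t_0(\rho)\) with the following property for large \(i\). If \(F\) has age at least \(t_0(\rho)\) and \(\hgt F\ge\rho\), then \(F\) is \((\hgt F/\Theta)\)-free, and its images after one more step have height larger than \(\hgt F/\Theta\).
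\end{lemma}
\begin{proof}
Let \(F\) be the image, after \(t\) steps, of a section with twist \(h\). For a suitable word \(w\) of length \(t\), it has the twist
\[B_i^t(wy)h(wy,wy')B_i^t(wy')^{-1}=B_i^t(wy)B_i^t(wy')^{-1}\big(\id+O((K\theta)^t)\big).\]
The same applies to \(E\), with \(A\) in place of \(B_i\). Given \(\eta>0\), fix \(t\) large and then take \(i\) large. Every section \(F\) of age at least \(t\) then has a twist within \(\eta\) of a twist of \(E\). Hence
\[e(F(y),E(y))\le Ce(F(y'),E(y'))+C\eta\]
for all \(y,y'\), with \(C\) independent of \(\eta\). Taking \(\eta\le\rho/(2C)\) proves the first claim. The second follows, after increasing \(\Theta\), because \(E\) is \(A\)-invariant and \(B_i\to A\).
\end{proof}

\begin{lemma}[Non-concentration]\label{nonconcentration}
Given \(\rho,p>0\) there is \(\delta'>0\) such that, for every large \(n\) and all \(i\ge i(n)\), every \(\rho\)-free section \(F\) satisfies
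\[\nu_i\{x:|s_n(x)|_{F(x)}\le\delta'\}\le p .\]
\end{lemma}
\begin{proof}
By compactness, (\ref{closed}) and proposition \ref{equator}, there is \(\delta'\) such that \(\mu\{|S|_F\le2\delta'\}\le p/3\) for all \(\rho\)-free \(F\). Consider the condition
\[q_n(x)\ge1/2\quad\text{or}\quad|s_n(x)|_{F(x)}\le\delta'.\]
For the cocycle \(A\) and large \(n\), it has \(\mu\)-probability at most \(2p/3\) for all such \(F\). It is a closed condition on \((B,F,x)\). So its probability is upper semicontinuous in \((B,F,\nu)\), and the lemma follows from the compactness of the set of \(\rho\)-free sections.
\end{proof}

\subsection{Estimates below the first bad scale}

Write \(L_T=\int\log\|M_T\|\,d\nu_i\). Given \(\zeta>0\), set
\[N=N_i=\inf\{T\ge1:L_T<(\Lambda-\zeta)T\}.\]
By (\ref{inf}), \(N_i\to\infty\). The proof of the next lemma is in the spirit of the avalanche principle of Goldstein and Schlag \cite{gs}.

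\begin{lemma}\label{scales}
Let \(\e\in(0,1)\). There is \(\delta\in(0,1/2)\) with \(\mu\{e(E^u,E)\le4\delta\}<\e/4\). For this \(\delta\) and every \(\zeta\le\e g/140\) there are \(\delta'>0\) and \(T_0\) such that, for large \(i\) and \(T_0\le T<N/3\):
\begin{enumerate}
\item \(\nu_i\{q_T(x)>e^{-gT/2}\text{ or }\dist(u_T(x),E(\s^Tx))<2\delta\}\le\e\);
\item \(\nu_i\{|s_T(x)|_{F(x)}\le\delta'\}\le\e\) for every \((\delta/\Theta)\)-free section \(F\).
\end{enumerate}
\end{lemma}
\begin{proof}
The number \(\delta\) exists because \(S\) kills \(E\) but not \(E^u\).

The subadditive ergodic theorem for \((A,\mu)\) holds in \(L^1\). Apply it at one large time, pass to \((B_i,\nu_i)\) by continuity, and use subadditivity. We find \(n_0\) such that for large \(i\) and all \(T\ge n_0\),
\[\int(\log\|M_T\|-\Lambda T)^+d\nu_i\le\zeta T,\qquad\int(\log\|\wedge^2M_T\|-(2\Lambda-g)T)^+d\nu_i\le\zeta T .\]
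If also \(T<N\), then \(|L_T-\Lambda T|\le\zeta T\), so \((\Lambda T-\log\|M_T\|)^+\) has mean at most \(2\zeta T\). Since \(q_T=\|\wedge^2M_T\|/\|M_T\|^2\), Markov's inequality gives
\begin{equation}\label{gap}
\nu_i\{q_T>e^{-gT/2}\}\le10\zeta/g .
\end{equation}

Let \(n_0\le n\le T<N/3\). We claim that
\begin{equation}\label{coherence}
\nu_i\{d(s_T,s_n)>2e^{-gn/4}\}\le60\zeta/g .
\end{equation}
Put \(k=\lceil T/n\rceil\). Then \(T+kn\le3T\) and \(L_{T+kn}-L_T\ge(\Lambda-3\zeta)kn\). So there is \(T'\in\{T+n,\ldots,T+kn\}\) with \(L_{T'}-L_{T'-n}\ge(\Lambda-3\zeta)n\). The function
\[f_t=\log\|M_t\|+\log\|M_{T'-t}\circ\s^t\|-\log\|M_{T'}\|\]
is non-negative. Its mean is at most \(4\zeta n\) for \(t=n\), and at most \(6\zeta T\) for \(t=T\). By (\ref{align}), \(d(s_{T'},s_t)\le q_te^{f_t}\). By (\ref{gap}) and Markov's inequality, this is at most \(e^{-gt/4}\) for both values of \(t\), outside a set of measure \((10+10+16+24)\zeta/g\). This proves (\ref{coherence}). Splitting off the last factors instead of the first ones, we get the same bound for \(d(u_T,u_n\circ\s^{T-n})\).

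Apply lemma \ref{nonconcentration} with \(\rho=\delta/\Theta\) and \(p=\e/2\), and call the resulting constant \(2\delta'\). Fix a large \(n\ge n_0\), with \(4e^{-gn/4}\le\min(\delta,\delta')\). The closed condition ``\(q_n\ge1/2\) or \(\dist(u_n,E\circ\s^n)\le3\delta\)'' has probability less than \(\e/3\) for \((A,\mu)\). So it has probability at most \(\e/2\) for \((B_i,\nu_i)\) when \(i\) is large. Both statements now follow from (\ref{gap}) and the two versions of (\ref{coherence}), with \(T_0=n\).
\end{proof}

\section{Exit times along one step extensions}\label{exit}

We fix constants in the following order. Let \(c,m\) be as in proposition \ref{freezing}. Choose \(\kappa\in(0,1/10)\) with \(4C_0\kappa\le g/20\), and let \(R_0\) be given by that proposition for the parameter \(\kappa/g\). Choose an integer \(J\ge\max(1/\kappa,3R_0/g)\) and set
\[\e=\frac1{4J(m+1)D}.\]
Suppose that (\ref{goal}) fails. Passing to a subsequence, we find \(0<\zeta\le\e g/140\) with \(\Lambda_j(B_i,\nu_i)<\Lambda-\zeta\) for all \(i\). Then \(N=N_i\) is finite. Let \(\delta,\delta',T_0\) be given by lemma \ref{scales}.

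The \emph{exit time} of a section \(F\) is the stopping time
\[\tau_F=\inf\{t\ge0:\hgt F_t>\delta\}.\]
If \(F\) lies over \(a\) and \(w\) is a word ending in \(a\), set
\[\overline\tau(F,w)=\int\min(\tau_F,N)\,d(\nu_i)_w,\qquad U_k=\sup\{\overline\tau(F,w):\dim F=k\}.\]
Thus \(U_0=N\) and \(U_{\dim V}=0\). Passing to a further subsequence, we assume that each \(U_k\) either is bounded or tends to infinity with \(i\).

\begin{lemma}[Main lemma]\label{mainlemma}
There is \(C\) such that, for every \(\rho\in(0,1]\) and all \(i\ge i(\rho)\), every \(\rho\)-free section \(v\) of dimension one satisfies
\[\overline\tau(v,w)\le C\log(2/\rho)\quad\text{for all }w .\]
\end{lemma}

\subsection{Proof of theorem \ref{onesided}}

We first derive a contradiction from lemma \ref{mainlemma}. Using a twist of \(E\), choose over each symbol a section \(v\) of dimension one which is nowhere contained in \(E\). Let \(x\) have law \(\nu_i\). Passing to a subsequence, we may assume that the limits
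\[p_k=\lim_{i\to\infty}\frac1N\sum_{t<N}\nu_i\{\Theta^{-k-1}<\hgt v_t\le\Theta^{-k}\}\]
exist for all \(k\ge0\). Since \(\sum p_k\le1\), we have \(\liminf kp_k=0\).

Fix \(k\) with \(\Theta^{-k}\le\delta\), and let \(t_0=t_0(\Theta^{-k-1})\). Consider the maximal intervals of times \(t\in[t_0,N)\) during which \(\hgt v_t\le\Theta^{-k}\). An interval which starts at \(s\) is no longer than the exit time of \(v_s\). If \(s>t_0\), then lemma \ref{old} shows that \(\hgt v_s>\Theta^{-k-1}\) and that \(v_s\) is \(\Theta^{-k-2}\)-free. The section \(v_{t_0}\) is \(\rho_0\)-free for some \(\rho_0>0\) independent of large \(i\), because this is so for the images under \(A\). By lemma \ref{mainlemma},
\[\limsup_{i\to\infty}\frac1N\sum_{t<N}\nu_i\{\hgt v_t\le\Theta^{-k}\}\le Ckp_k ,\]
where \(C\) does not depend on \(k\).

Given \(p>0\), choose \(k\) with \(Ckp_k\le p\). Let \(\delta''\) be the constant of lemma \ref{nonconcentration} for \(p\) and \(\rho=\Theta^{-k-1}\). Fix a large \(n\), with \(\log(1/\delta'')\le pn\). Put \(a_t=\log|M_t(x)v(x)|\), where \(v(x)\) is represented by a unit vector. We have
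\[a_{t+n}-a_t\ge\log\|M_n(\s^tx)\|+\max\big(\log|s_n(\s^tx)|_{v_t(\s^tx)},\,-2C_0n\big).\]
If \(t\ge t_0\) and \(\hgt v_t>\Theta^{-k}\), then \(v_t\) is \(\rho\)-free. In this case the last term is at least \(-pn\) with conditional probability at least \(1-Dp\). Taking expectations and summing over \(t<N\), we obtain
\[\frac{L_N}N\ge\frac1N\int a_N\,d\nu_i\ge\frac{L_n}n-p-2C_0(1+D)p-o(1)\]
as \(i\to\infty\). Since \(\lim_iL_n/n\ge\Lambda\), this contradicts \(L_N<(\Lambda-\zeta)N\) when \(p\) is small. \qed

\subsection{Reduction to one step}

We turn to lemma \ref{mainlemma}. Let \(v\) be a \(\rho\)-free section of dimension one over \(a\), and put \(\tau=\min(\tau_v,N)\). In what follows \(C\) does not depend on \(\rho\) or \(v\), and ``\(i\) large'' may depend on \(\rho\) but not on \(v\).

\begin{lemma}[One step inequality]\label{onestep}
If \(U_k\to\infty\), then for large \(i\)
\[\int_{[a]}\min(\tau,U_k)\,d\nu_i\le C\int_{[a]}\min(\tau,U_{k+1})\,d\nu_i+C\log(2/\rho).\]
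\end{lemma}

Lemma \ref{mainlemma} follows by chaining these inequalities from \(k=0\) up to the first \(k\) for which \(U_k\) is bounded, and using (\ref{conditional}). The rest of this section proves lemma \ref{onestep}.

\subsection{Extremal sections}

Call \(U_k-\overline\tau(F,w)\ge0\) the deficit of a pair \((F,w)\) with \(\dim F=k\). The number \(\overline\tau(F,w)\) is at most \(1\) plus the average of its values after one more step. By (\ref{conditional}), one step therefore turns a deficit \(\eta\) into a deficit at most \(D(1+\eta)\). Start from a pair of deficit at most \(1\) and follow a word of bounded length leading to \(a\). We obtain, for each \(i\), a section \(F\) over \(a\) and a word \(w\) with
\[\overline\tau(F,w)\ge U_k-C .\]

\begin{claim}
The height of \(F\) tends to \(0\) as \(i\to\infty\).
\end{claim}
\begin{proof}
The image of \((F,w)\) along any fixed word has bounded deficit. Since \(U_k\to\infty\), its height is at most \(\delta\) for large \(i\). So if \(F^*\) is an accumulation point of the sections \(F\), all its images under \(A\) have height at most \(\delta\). For the cocycle \(A\) and \(\mu\)-a.e. \(x\), we have \(\dist(u_n(x),E(\s^nx))\ge2\delta\) for infinitely many \(n\), by ergodicity and the choice of \(\delta\). By (\ref{slow}), \(S\) kills \(F^*\) almost everywhere. Proposition \ref{equator} gives \(F^*\subset E\).
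\end{proof}

We take \(i\) so large that \(\hgt F\le\rho/2\). Then \(e(v,F)\ge\rho/2\) everywhere. So the map
\[G=F+v:[a]\to\Gr_{k+1}(V)\]
has Lipschitz constant at most \(C/\rho\), and
\begin{equation}\label{sum}
|\ell|_{G(x)}\le C\rho^{-1}\max(|\ell|_{F(x)},|\ell|_{v(x)}).
\end{equation}

Let \(\PP\) and \(\E\) refer to \((\nu_i)_w\), and put \(\tau'=\min(\tau,\tau_F)\). On the event \(\tau_F>\tau\), the conditional expectation of \(\min(\tau_F,N)-\tau\) at time \(\tau\) is at most \(U_k\). (This is the property called ``new better than used in expectation'' in reliability theory.) Hence
\[U_k-C\le\E\tau'+U_k\,\PP(\tau_F>\tau),\]
that is, \(U_k\PP(\tau_F\le\tau)\le\E\tau'+C\). It follows that
\begin{equation}\label{extremal}
\E\min(\tau,U_k)\le\E\tau'+U_k\PP(\tau_F\le\tau)\le2\,\E\tau'+C .
\end{equation}

\subsection{The joint exit time}

\begin{claim}\label{tail}
Let \(t_*=\lceil C_*(U_{k+1}+\log(2/\rho))\rceil\), where \(C_*\) is a large constant. If \(t\ge t_*\) and \(Jt<N/3\), then
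\[\PP(\tau'>Jt)\le\frac1{2J}\,\PP(\tau'>t).\]
\end{claim}
\begin{proof}
Put \(H=Jt\), so that \(t\le\kappa H\). Let \(\Omega\) be the set of \(x\in[a]\) such that \(\tau'>H\) and
\[q_{H-t}(\s^tx)\le e^{-g(H-t)/2},\qquad\dist(u_{H-t}(\s^tx),E(\s^Hx))\ge2\delta .\]
By lemma \ref{scales}(1) and (\ref{conditional}) at time \(t\),
\begin{equation}\label{outside}
\PP(\tau'>H)\le\PP(\Omega)+D\e\,\PP(\tau'>t).
\end{equation}

For \(x\in\Omega\) let \(\ell(x)=s_H(x)\). If \(0\le l\le\kappa H\), then \(q_{H-l}(\s^lx)\le e^{2C_0\kappa H}q_{H-t}(\s^tx)\). The form \(B_i^l(x)\cdot\ell(x)\) is proportional to \(\xi\circ M_{H-l}(\s^lx)\), where \(\xi\) is the scalar product with \(u_H(x)\). The norm of the latter form is at least \(e^{-2C_0l}\|M_{H-l}(\s^lx)\|\). So (\ref{align}) and the choice of \(\kappa\) give
\begin{equation}\label{orbit}
d\big(B_i^l(x)\cdot\ell(x),\,s_{H-l}(\s^lx)\big)\le e^{-2gH/5}\qquad(0\le l\le\kappa H).
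\end{equation}

At time \(H\) both \(F_H\) and \(v_H\) have height at most \(\delta\). By (\ref{slow}), \(s_{H-t}(\s^tx)\) has norm at most \(2\delta^{-1}e^{-2gH/5}\) on \(F_t(\s^tx)\) and on \(v_t(\s^tx)\). Use (\ref{orbit}) with \(l=t\), and return to time \(0\) at the cost of a factor \(e^{2C_0t}\le e^{gH/40}\). By (\ref{sum}), if \(C_*\) is large,
\[|\ell(x)|_{G(x)}\le C(\delta\rho)^{-1}e^{-3gH/8}\le e^{-R},\qquad\text{where } R=gH/3 .\]
We have \(R/R_0\ge t\), and the Lipschitz constant of \(G\) is at most \(e^t\). So proposition \ref{freezing} applies. Let \(\Omega'\) be one of the \(m\) pieces. Its integer \(n\) satisfies \(t\le n\) and \(2n\le\kappa H\).

Let \(z\) be a word of length \(n+1\) such that \([z]\) meets \(\Omega'\). Since \(n\ge t\), we have \([z]\subset\{\tau'>t\}\). Regard \(P=P^z\) as a constant section over \(a\), and let \(l\) be the first time \(l\ge n\) with \(\hgt P_l>\delta\). On \([z]\), \(P_n\) is a fixed section of dimension \(k+1\). As \(cn\le N\), Markov's inequality gives
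\[\PP\big(l>(1+c)n\mid[z]\big)\le U_{k+1}/(cn).\]
Suppose that \(l\le(1+c)n\). Then \(P_l\) is \((\delta/\Theta)\)-free, by lemma \ref{old}. If \(x\in\Omega'\), proposition \ref{freezing} and (\ref{orbit}) give
\[|s_{H-l}(\s^lx)|_{P_l(\s^lx)}\le e^{-cn}+2e^{-2gH/5}\le\delta'.\]
By lemma \ref{scales}(2), this inequality has conditional probability at most \(D\e\) at the stopping time \(l\). Summing over the words and the pieces, and using (\ref{outside}), we get
\[\PP(\tau'>H)\le\Big((m+1)D\e+\frac{mU_{k+1}}{ct}\Big)\PP(\tau'>t).\]
The first term in the parentheses equals \(1/(4J)\). The second is at most \(1/(4J)\) if \(C_*\) is large.
\end{proof}

By claim \ref{tail}, \(\PP(\tau'>J^lt_*)\le(2J)^{-l}\PP(\tau'>t_*)\) as long as \(J^lt_*\le N/4\). Since \(\tau'\le N\),
\begin{align*}
\tfrac14\E\tau'\le\E\min(\tau',N/4)&\le\E\min(\tau',t_*)+\sum_{l\ge0}J^{l+1}t_*(2J)^{-l}\PP(\tau'>t_*)\\
&\le(1+2J)\,\E\min(\tau,t_*)\\
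&\le C\,\E\min(\tau,U_{k+1})+C\log(2/\rho).
\end{align*}
Together with (\ref{extremal}) and (\ref{conditional}), this proves lemma \ref{onestep}. The proofs of theorems \ref{onesided} and \ref{twosided} are complete.

\section{Proof of theorem \ref{sharp}}\label{example}

The notation of this section is independent of that of sections \ref{sections}--\ref{exit}. Fix \(b\) with \(1/3<b<\min(1/2,1/r)\), and put \(M=\theta^{-b}\). Let \(\e>0\) be small, and in particular such that
\[3b-2\e>1,\qquad r(b+2\e)<1 .\]
Let \(\mu\) be the Bernoulli measure on \(\{0,1\}^{\mathbb Z}\) which gives weight \(\e^2/2\) to the symbol \(1\).

\subsection{The cocycle}

Define multipliers \((a,c)=(M,\theta^\e)\) if \(x_0=0\), and \((a,c)=(1,M)\) if \(x_0=1\). Their values at \(\s^tx\) are denoted by \(a_t,c_t\). We use three kinds of blocks:
\begin{align*}
Q&:(s,u,s',u')\mapsto\big(cs,\ a(u-s),\ c(s'+u),\ a(u'-s')\big),\\
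R&:(u,s')\mapsto\big(au,\ c(s'+u)\big),\\
\text{line}&:z\mapsto\theta^{-\e}z .
\end{align*}
An integer \(k\) will be chosen later. The cocycle \(A\) is the direct sum of copies \(Q_*,Q_0,\ldots,Q_k\) of \(Q\), one copy of \(R\), and lines with coordinates \(z_-,z_0,\ldots,z_k\).

The two values of \(A\) are triangular, and a diagonal conjugacy makes their off-diagonal entries as small as we like. So (\ref{bunching}) holds with \(K=\theta^{-b-2\e}\), and \(A\) is \(r\)-bunched. The coordinates \(s,s'\) contribute negative exponents and the others positive ones. Let \(j\) be the number of positive exponents. Then \(\Lambda_{j\pm1}(A,\mu)<\Lambda_j(A,\mu)\).

\subsection{Marked sequences}

Let \(n\) be large. Call \(x\) \emph{marked} if \(x_t=1\) for \(|t|\le n\) and \(x_{\pm(n+1)}=0\). Call a marked sequence \emph{good} if, for every \(t\), there are at most \(\e^2t\) ones among the \(t\) symbols which follow this word, and likewise among the \(t\) symbols which precede it. By the law of large numbers, the conditional probability that a marked sequence is good is a positive constant, independent of \(n\).

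We write \(f\lesssim f'\) for \(f\le C\theta^{-h_0n}f'\). Here \(C\) may depend on the fixed parameters, but \(h_0\) is an absolute constant. Put \(w_t=\prod_{0\le l<t}c_l/a_l\) and
\[\alpha(x)=\sum_{t\ge1}\prod_{l=1}^t\frac{c_{-l}}{a_{-l}},\qquad\beta(x)=\sum_{t\ge0}w_t,\qquad\gamma(x)=\sum_{t\ge0}\beta(\s^tx)\sum_{l>t}w_l .\]

Let \(x\) be good. Up to factors \(\theta^{O(n+\e^2t)}\), the products of the first \(t\) multipliers \(a\) and \(c\), in the future or in the past, are \(\theta^{-bt}\) and \(\theta^{\e t}\). Hence \(\alpha(\s^{-t}x)\), \(\beta(\s^tx)\) and \(\gamma(\s^tx)\) are \(\lesssim\theta^{-O(\e^2t)}\). Moreover \(w_t=M^t\) for \(t\le n+1\), and \(w_{n+1+t}=M^{n+1}\theta^{(b+\e+O(\e^2))t}\). Therefore
\begin{equation}\label{domain}
\alpha\ge M^n,\qquad\beta\ge M^n,\qquad0\le\gamma\le CM^{2n}.
\end{equation}
For \(m\ge n+1\), let \(\alpha_m,\beta_m,\gamma_m\) be the values at the good sequence obtained by replacing \(x_t\) with \(0\) for \(|t|>m\). Comparing the tails of the series gives
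\begin{equation}\label{truncation}
|\alpha-\alpha_m|+|\beta-\beta_m|+|\gamma-\gamma_m|\lesssim\theta^{bm}.
\end{equation}

Along an orbit of \(Q\), let \(L_t\) and \(L_t'\) be the values at time \(t\) of the forms
\[u-\beta(\s^tx)s\qquad\text{and}\qquad u'-\beta(\s^tx)s'-\gamma(\s^tx)s .\]
From \(\beta=1+\frac ca\,\beta\circ\s\) and \(\gamma=\frac ca(\beta\cdot\beta\circ\s+\gamma\circ\s)\) we get
\begin{equation}\label{forms}
L_{t+1}=a_tL_t,\qquad L'_{t+1}=a_tL'_t-c_t\beta(\s^{t+1}x)L_t .
\end{equation}
So the equations
\begin{equation}\label{stable}
u=\beta s,\qquad u'=\beta s'+\gamma s
\end{equation}
are preserved by \(Q\). Since \(\alpha\circ\s=\frac ca(\alpha+1)\), so are the equations
\begin{equation}\label{unstable}
s=0,\qquad s'=\alpha u .
\end{equation}
For \(t\ge0\), a unit vector satisfying (\ref{stable}) has size \(\lesssim\theta^{\e t/2}\) at time \(t\). A unit vector satisfying (\ref{unstable}) has size \(\lesssim\theta^{(b-\e)t}\) at time \(-t\). The same holds in the block \(R\), for the equations \(u=0\) and \(s'=\alpha u\) respectively.

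\subsection{Linearization}

\begin{lemma}\label{linearization}
Let \(\varphi(\beta,\gamma)\) and \(\psi(\alpha)\) be functions with finite \(C^2\) norms on the region (\ref{domain}). For good \(x\) and \(t>n\) there are a form \(\xi_t\) on \(\R^4\), depending only on \(x_0,\ldots,x_{2t}\), and a vector \(\zeta_t\in\R^2\), depending only on \(x_{-2t},\ldots,x_0\), such that
\[|\xi_t|\lesssim\|\varphi\|_{C^2}\theta^{(3b-\e)t},\qquad|\zeta_t|\lesssim\|\psi\|_{C^2}\theta^{(3b-\e)t}.\]
Furthermore, for \(T>n\),
\begin{align*}
\Big|\varphi(\beta,\gamma)-\sum_{n<t\le T}\xi_t\big(Q^t(x)(1,\beta,0,\gamma)\big)\Big|&\lesssim\|\varphi\|_{C^2}\theta^{4bT},\\
\Big|\psi(\alpha)-\sum_{n<t\le T}(s'-\alpha u)\big(R^t(\s^{-t}x)\zeta_t\big)\Big|&\lesssim\|\psi\|_{C^2}\theta^{4bT}.
\end{align*}
\end{lemma}
\begin{proof}
We may assume that both \(C^2\) norms are \(1\). For \(t>n\) let \(P_t\) be the first order Taylor polynomial of \(\varphi\) at \((\beta_{2t},\gamma_{2t})\), and let \(P_n=0\). Write
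\[P_t-P_{t-1}=\kappa_0+\kappa_1(\beta-\beta_{2t})+\kappa_2(\gamma-\gamma_{2t}).\]
By (\ref{truncation}), \(|\kappa_0|\lesssim\theta^{4bt}\) and \(|\kappa_1|+|\kappa_2|\lesssim\theta^{2bt}\). For \(t=n+1\) these bounds hold because of the factor \(\theta^{-h_0n}\). Set
\[\xi_t=\big(\kappa_0s+\kappa_1(u-\beta_{2t}s)+\kappa_2(u'-\beta_{2t}s'-\gamma_{2t}s)\big)\circ Q^t(x)^{-1}.\]
The form \(s\circ Q^t(x)^{-1}\) has norm \(\lesssim\theta^{-2\e t}\). By (\ref{forms}) for the truncated sequence, the other two forms have norm \(\lesssim\theta^{(b-\e)t}\) after composition with \(Q^t(x)^{-1}\). This bounds \(\xi_t\). The sum in the statement telescopes to \(P_T(\beta,\gamma)\), and Taylor's formula concludes.

For \(\psi\), write the difference of consecutive Taylor polynomials as \(\kappa_0+\kappa_1(\alpha-\alpha_{2t})\) and set
\[\zeta_t=R^t(\s^{-t}x)^{-1}\big(\kappa_0(0,1)-\kappa_1(1,\alpha_{2t})\big).\]
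The preimages of \((0,1)\) and \((1,\alpha_{2t})\) have norms \(\lesssim\theta^{-2\e t}\) and \(\lesssim\theta^{(b-\e)t}\). We conclude in the same way.
\end{proof}

Put \(\eta=\theta^{(1+\e)n}\) and \(\Gamma=\theta^{hn}(\eta M^{2n})^k\), where \(h\) is a large absolute constant. We will apply the lemma to
\[\varphi_i=\Gamma\eta^{-i}\binom ki(-\gamma)^{k-i}\beta^{-2k}\quad(0\le i\le k),\qquad\psi=\eta^{-3}\Gamma^{-1}\alpha^{-k}.\]
With \(W=\alpha\beta^2+\gamma\), the binomial formula gives
\begin{equation}\label{loop}
\eta^3\psi\sum_{i=0}^k(\eta W)^i\varphi_i=1 .
\end{equation}
Since \(\eta M^{2n}\le1\), we have \(\|\varphi_i\|_{C^2}\le C\theta^{hn}(\eta M^{2n})^{k-i}\le C\theta^{hn}\). We also have \(\|\psi\|_{C^2}\le C\eta^{-3}\theta^{-hn}(\eta M^{3n})^{-k}\). As \(3b>1+\e\), we can fix \(k\), independent of \(n\), so that \(\|\psi\|_{C^2}\le C\theta^{hn}\).

\subsection{The perturbation}

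Let \(T=\lfloor c_*/\mu(\text{marked})\rfloor\), where \(c_*>0\) is a small constant. It grows exponentially with \(n\). We set
\[B_n(x)=A(x)\Big(\id+\sum_{|t|\le T}Z_t(\s^{-t}x)\Big).\]
The matrix \(Z_t(x)\) is zero if \(x\) is not marked, or if \(0<|t|\le n\). Otherwise it is defined as follows.

For \(n<t\le T\), \(Z_t\) adds \(-\theta^{-\e t}\xi_{t,i}(p)\) to each coordinate \(z_i\), \(0\le i\le k\). Here \(p\) is the component in \(Q_0\), and \(\xi_{t,i}\) is the form associated with \(\varphi_i\). The matrix \(Z_{-t}\) adds \(\theta^{-\e t}z_-\zeta_t\) to the component in \(R\). Each of these is set to zero if the symbols on which it depends are not those of a good sequence.

Let \(y\) denote the coordinate \(s'\) of \(R\), and put \(u'(Q_{k+1})=0\). The matrix \(Z_0\) adds
\begin{itemize}
\item \(\eta y\) to \(s(Q_*)\);
\item \(\eta^2y\) to \(s(Q_0)\), and \(\eta\,u(Q_*)\) to \(u(Q_0)\);
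\item \(\eta\,(z_i+u'(Q_{i+1}))\) to \(s(Q_i)\), for \(1\le i\le k\);
\item \(-\eta\,(z_0+u'(Q_1))\) to \(z_-\).
\end{itemize}

A function of the coordinates in \([-m,m]\) has Lipschitz norm at most \(3\theta^{-m}\) times its supremum. This applies to \(Z_t\circ\s^{-t}\) with \(m=|t|+n+1\). Therefore
\[\|B_n-A\|_{\mathrm{Lip}}\le C\theta^{\e n}+C\theta^{(h-h_0-1)n}\sum_{t>n}\theta^{(3b-2\e-1)t},\]
which tends to \(0\) if \(h>h_0+1\).

\begin{lemma}[A vector contracted in both directions]\label{homoclinic}
There is \(c'>0\) such that the following holds for large \(n\). Let \(x\) be good, and suppose that \(\s^tx\) is not marked for \(0<|t|\le4T\). Then there is a vector \(v\) with \(|v|\ge1\) whose \(B_n\)-orbit over \(x\) has norm at most \(e^{-c'T}\) at all times \(t\) with \(2T\le|t|\le3T\).
\end{lemma}
\begin{proof}
Between times \(-3T\) and \(3T\), the only perturbations are the matrices \(Z_t(x)\). We define \(v\) by its components. In \(R\) it is \((0,1)\), so that \(y=1\). Put \(z_i=\eta^2\varphi_i\) for \(0\le i\le k\). Define numbers \(\iota_*=\eta\), \(\iota_{k+1}=0\) and
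\[\iota_i=\eta\,(z_i+W\iota_{i+1})\qquad(i=k,\ldots,0).\]
For \(i=*,1,\ldots,k\), the component in \(Q_i\) is \(\iota_i(0,\beta,\alpha\beta,W)\). The component in \(Q_0\) is \(\eta^2(0,0,0,\gamma)\). Finally \(z_-=\iota_0\). By (\ref{loop}), \(\iota_0\psi(\alpha)=1\).

Consider the future. The vector \(v+Z_0v\) has components \(\iota_i(1,\beta,\alpha\beta,W)\) in \(Q_i\) for \(i\ne0\), and \(\eta^2(1,\beta,0,\gamma)\) in \(Q_0\). They all satisfy (\ref{stable}). Its coordinate \(z_-\) is \(0\), and its component in \(R\) is \((0,1)\). All these components evolve under \(A\) from then on, and decay. At a time \(t>T\), the coordinate \(z_i\) equals \(\eta^2\theta^{-\e t}\) times the first error term of lemma \ref{linearization}. This is exponentially small in \(T\) for \(t\le3T\).

Consider the past. The components of \(v\) in the blocks \(Q_i\) satisfy (\ref{unstable}), so they decay backwards. So do the lines, and \(z_-=\iota_0\theta^{\e t}\) at time \(-t\). At a time \(-t'<-T\), the component in \(R\) is therefore the preimage under \(R^{t'}(\s^{-t'}x)\) of
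\[(0,1)-\iota_0\sum_{n<t\le T}R^t(\s^{-t}x)\zeta_t .\]
This vector has norm at most \(e^{O(n)}\). Since \(\iota_0\psi(\alpha)=1\), the value of \(s'-\alpha u\) on it is \(\iota_0\) times the second error term of lemma \ref{linearization}. So its preimage is exponentially small in \(T\) for \(2T\le t'\le3T\).

All these bounds hold up to factors \(e^{O(n)}\), which are negligible because \(n=O(\log T)\).
\end{proof}

\subsection{Loss of growth}

Let \(\Omega_n\) be the set of \(x\) such that \(\s^{t_0}x\) satisfies the hypotheses of lemma \ref{homoclinic} for some \(t_0\in[2T,3T)\). Two occurrences of the marking word can overlap only in an end symbol. So, given that a sequence is marked, the probability of another mark within distance \(4T\) is \(O(c_*)\). The events corresponding to different \(t_0\) are disjoint. Hence, if \(c_*\) is small, \(\mu(\Omega_n)\) is bounded away from \(0\).

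Write \(\Lambda_l=\Lambda_l(A,\mu)\), and suppose that \(\Lambda_j(B_n,\mu)\to\Lambda_j\). Cut products into long blocks, and use the uniform convergence \(B_n\to A\) and the ergodic theorem. We find that, with probability tending to \(1\),
\[\log\|\wedge^lB_n^{t'-t}(\s^tx)\|\le(t'-t)\Lambda_l+o(T)\]
for all \(l\) and all \(0\le t\le t'\le5T\). By (\ref{inf}) and our assumption, it follows that, with probability tending to \(1\),
\begin{equation}\label{fullgrowth}
\log\|\wedge^jB_n^{5T}(x)\|\ge5T\Lambda_j-o(T).
\end{equation}

Take \(x\in\Omega_n\) with these properties, and split \(B_n^{5T}(x)=\Pi_+\Pi_-\) at time \(t_0\). For \(l=j\) the upper bound is attained, up to \(o(T)\), by both factors. Since \(\Lambda_{j\pm1}<\Lambda_j\), the \(j\)-th singular values of \(\Pi_\pm\) are exponentially large in \(T\), and the next ones are exponentially small.

Let \(P_-\) be the span of the \(j\) top left singular vectors of \(\Pi_-\), and \(P_+\) that of the \(j\) top right singular vectors of \(\Pi_+\). The direction of the vector \(v\) of lemma \ref{homoclinic} is exponentially close to \(P_-\) and to \(P_+^\perp\). So the orthogonal projection \(P_-\to P_+\) has exponentially small determinant. Consequently, for some \(c''>0\),
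\[\|\wedge^j(\Pi_+\Pi_-)\|\le e^{-c''T}\,\|\wedge^j\Pi_+\|\,\|\wedge^j\Pi_-\|.\]
This contradicts (\ref{fullgrowth}), and proves the two-sided statement.

\subsection{The one-sided case}

Let \(r<1\), and let \(\theta_1\) be the parameter of the one-sided shift. Write \(\theta_1=\theta^\kappa\) with \(r/3<\kappa<1/3\). Take the two-sided example above with \(b\) close to \(1/3\) and \(\e\) small. Then \(K^r\theta_1<1\) and \((K\theta)^{1/2}<\theta_1\).

Apply lemma \ref{holonomy}. Since \(A\) depends only on \(x_0\), we have \(\widetilde A=A\). The cocycles \(\widetilde B_n\) converge to \(A\) uniformly and are uniformly Lipschitz for the parameter \((K\theta)^{1/2}\). So they converge in the Lipschitz norm for \(\theta_1\). They have the same exponents as \(B_n\), and this completes the proof of theorem \ref{sharp}. \qed

\begin{thebibliography}{99}

\bibitem{aev} A. Avila, A. Eskin and M. Viana, \emph{Continuity of the Lyapunov exponents of random matrix products}, arXiv:2305.06009.

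\bibitem{bbb} L. Backes, A. Brown and C. Butler, \emph{Continuity of Lyapunov exponents for cocycles with invariant holonomies}, J. Mod. Dyn. 12 (2018).

\bibitem{bstv} A. C. Barreto, A. S\'anchez, E. H. Y. Tall and M. Viana, \emph{H\"older regularity of the top Lyapunov exponent for random matrix products with low-dimensional equator}, arXiv:2610.17153.

\bibitem{barrientos} P. G. Barrientos, \emph{Pointwise H\"older continuity of Lyapunov exponents of random matrix products}, arXiv:2610.12698.

\bibitem{bochi} J. Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{bg} J. Bochi and E. Garibaldi, \emph{Extremal norms for fiber-bunched cocycles}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{bv} C. Bocker-Neto and M. Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems 37 (2017). Problems are numbered as in arXiv:1012.0872.

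\bibitem{bgv} C. Bonatti, X. G\'omez-Mont and M. Viana, \emph{G\'en\'ericit\'e d'exposants de Lyapunov non-nuls pour des produits d\'eterministes de matrices}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003).

\bibitem{bowen} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{butler} C. Butler, \emph{Discontinuity of Lyapunov exponents near fiber bunched cocycles}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{dp} A. Daniilidis and J. C. H. Pang, \emph{Continuity and differentiability of set-valued maps revisited in the light of tame geometry}, J. Lond. Math. Soc. 83 (2011).

\bibitem{dries} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem{dkp} P. Duarte, S. Klein and M. Poletti, \emph{H\"older continuity of the Lyapunov exponents of linear cocycles over hyperbolic maps}, Math. Z. 302 (2022).

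\bibitem{fk} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem{gs} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).

\bibitem{ll} F. Ledrappier and P. Lessa, \emph{Exact dimension of dynamical stationary measures}, arXiv:2303.13341.

\bibitem{lv} Y. Liu and M. Viana, \emph{Regularity of Lyapunov exponents at one-point Lyapunov spectra: the semisimple case}, arXiv:2605.16718.

\bibitem{mv} E. C. Malheiro and M. Viana, \emph{Lyapunov exponents of linear cocycles over Markov shifts}, Stoch. Dyn. 15 (2015).

\bibitem{tall} E. H. Y. Tall, \emph{Log-H\"older continuity at zero Lyapunov gap for finite state Markov \(GL(2)\)-cocycles}, arXiv:2608.22157.

\bibitem{viana} M. Viana, \emph{Lectures on Lyapunov exponents}, Cambridge Univ. Press, 2014.

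\end{thebibliography}

\end{document}
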